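\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{{\mathbb P}^2}
\newcommand{\PL}{{\mathbb P}^1}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title[Uniform bounds in the Poincar\'e problem]{Uniform Bounds in the Poincar\'e Problem for Foliations of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a foliation of general type and degree $d$ on $\CP$. We prove that every irreducible invariant curve of geometric genus $g$ has degree at most $c(g+1)(d-1)$, where $c$ is an absolute constant. For the generic leaf of a rational first integral we obtain the bound $144(g+3)(d-1)$. Examples show that both bounds are optimal up to a constant factor. We also prove Pereira's conjecture that the height of $\F$ is bounded in terms of $d$.
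\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e \cite{Po} asked how to recognize the foliations of the complex projective plane which have a rational first integral, and reduced the question to bounding the degree of their algebraic leaves. Such bounds exist under restrictions on the singularities \cite{CL,Ca}. In general, as the families of Lins Neto \cite{LN} show, the degree of the foliation and the analytic type of its singularities do not suffice.

Pereira \cite{Pe} brought birational geometry into the problem. A foliation is of \emph{general type} if its canonical bundle is big after reduction of singularities. For such a foliation $\F$ of degree $d$, he bounded the degree of a first integral, and then of any invariant curve, in terms of $d$, the geometric genus $g$ of the curve, and the plurigenera of $\F$. He also showed that neither the genus nor the general type hypothesis can be dropped.

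For first integrals the plurigenera have since been eliminated. Pereira and Svaldi \cite{PS} obtained the bound $\big(4(42(2g-2))!\big)^2(4g-4)d$. Spicer and Svaldi \cite{SS} made the dependence on $g$ linear. Vassiliadis \cite{Va} gave a bound $c(g-1)d$ with an explicit constant, which exceeds $(14^{2151296})!$. Our first result, proved by a different method, has a constant of moderate size.

\begin{theorem}\label{T:integral}
Let $\F$ be a foliation of general type and degree $d$ on $\CP$ with a rational first integral. If the generic leaf has geometric genus $g$, then its degree is less than $144(g+3)(d-1)$.
\end{theorem}

The arguments of \cite{PS,SS,Va} use the fact that the leaf moves in a pencil. For an isolated invariant curve in the plane we know of no earlier bound depending only on $d$ and $g$. (When the ambient surface is of general type, see \cite{XZ}.) Our main result removes the integrability hypothesis without changing the order of the bound.

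\begin{theorem}\label{T:curve}
There is an absolute constant $c$ with the following property. If $\F$ is a foliation of general type and degree $d$ on $\CP$, and $C$ is an irreducible invariant curve of geometric genus $g$, then
\[
\deg C\le c\,(g+1)(d-1).
\]
\end{theorem}

Let $\G$ be a resolution of $\F$. The \emph{height} of $\F$ is the least $h>0$ such that $hK_\G$ has three algebraically independent sections. Pereira conjectured that it is bounded in terms of $d$ \cite[Conjecture 1]{Pe}. Effective birationality is known for $K_\G$ when the Hilbert function of the canonical model is fixed \cite{HL}, and for perturbations of $K_\G$ by the canonical bundle of the surface \cite{SS}. It fails for $K_\G$ on arbitrary surfaces \cite{Lu}. From Theorem \ref{T:curve} we deduce a strong form of the conjecture.

\begin{theorem}\label{T:height}
For every $d$ there is an integer $h(d)$ such that $|h(d)K_\G|$ defines a birational map whenever $\G$ is a resolution of a foliation of general type and degree $d$ on $\CP$. In particular the height is at most $h(d)$.
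\end{theorem}

The last section gives, for all $g\ge2$ and all $d\equiv2\pmod 3$, foliations of general type whose generic leaf has genus $g$ and degree $\frac13(4g+2)(d+1)$. Thus the order of the bounds in Theorems \ref{T:integral} and \ref{T:curve} cannot be improved.

\section{The canonical bundle of a foliation on a surface}\label{S:prelim}

This section collects known facts; see \cite{Br} for those on foliations. Surfaces are smooth and projective unless stated otherwise. We write line bundles additively and omit pull-backs by birational morphisms from the notation.

We write $D\preceq D'$ if $D'-D$ is pseudoeffective. The Zariski decomposition $D=D^++D^-$ has the following minimality property: if $D\equiv Q+E$ with $Q$ nef and $E$ effective, then $D^-\le E$. Applied to $D=(Q+(D-Q)^+)+(D-Q)^-$, it gives
\begin{equation}\label{E:nef}
Q \text{ nef and } Q\preceq D\quad\Longrightarrow\quad Q\preceq D^+ .
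\end{equation}
If $A,H$ are nef and $A^2>0$, the Cauchy--Schwarz inequality on the negative definite space $A^\perp$ gives, for every class $\Xi$,
\begin{equation}\label{E:hodge}
H\cdot\Xi\le\frac{H\cdot A}{A^2}\Big(A\cdot\Xi+\sqrt{(A\cdot\Xi)^2-A^2\,\Xi^2}\Big).
\end{equation}

The canonical and conormal bundles of a foliation $\F$ on $X$ satisfy $K_X=K_\F+N_\F^*$. On $\CP$ we have $K_\F=(d-1)H$, where $H$ is the class of a line. If $C$ is an irreducible invariant curve of geometric genus $g$, then
\begin{equation}\label{E:Z}
K_\F\cdot C=2g-2+Z(\F,C),
\end{equation}
where $Z(\F,C)$ counts the zeros of local generators of $\F$ lifted to the normalization of $C$. For smooth $C$ this reads $(N_\F^*+C)\cdot C=-Z(\F,C)$. The sum of the Milnor numbers of $\F$ is
\begin{equation}\label{E:mu}
\mu(\F)=c_2(X)-K_X\cdot K_\F+K_\F^2 .
\end{equation}
A blow-up with exceptional curve $\E$ changes $K_\F$ into $K_\F-l\E$ with $l\ge-1$, and so adds $1-l-l^2\le1$ to $\mu(\F)$.

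If $\G$ is reduced in the sense of Seidenberg, then $l\le0$, the curve $\E$ is invariant, and the new foliation is reduced. Hence, for $i,j\ge0$, the sections and the positive part of $iK_X+jK_\G$ do not depend on the reduced model $(X,\G)$. For $\G$ reduced and of general type we always write
\[
K_\G=P+N
\]
for the Zariski decomposition. By McQuillan's theorem (\cite{Mc}, \cite[Chapter 8]{Br}), the components of $N$ are smooth invariant rational curves. If $\G$ is relatively minimal, the connected components of $N$ are the maximal chains $\Gamma_1,\dots,\Gamma_r$ of such curves with nondegenerate singularities, $\Gamma_i^2\le-2$, $K_\G\cdot\Gamma_1=-1$, and $K_\G\cdot\Gamma_i=0$ for $i>1$. We call them \emph{twigs}. If a twig has \emph{order} $o=\det(-\Gamma_i\cdot\Gamma_j)$, its coefficients in $N$ are at least $1/o$, and that of $\Gamma_r$ is $1/o$.

A foliation is \emph{elementary} if none of its singularities has nilpotent linear part. A singularity with Milnor number $\mu$ is resolved into elementary ones by at most $2\mu+1$ blow-ups \cite[Theorem 8.15]{IY}. This gives the next lemma.

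\begin{lemma}\label{L:elem}
After at most $3\mu(\F)$ blow-ups, a foliation $\F$ becomes an elementary foliation $\HH$ with $\mu(\HH)\le4\mu(\F)$.
\end{lemma}

By the Poincar\'e--Dulac theorem, an elementary singularity which is not reduced is generated in suitable coordinates by $x\partial_x+(ny+x^n)\partial_y$ or by $px\partial_x+qy\partial_y$, with $p,q$ coprime positive integers. In the second case we call it \emph{dicritical of weight $pq$}. Its minimal resolution takes at most $pq$ blow-ups, and only the last exceptional curve $E$ is not invariant. The order along $E$ is the monomial valuation with values $p,q$ on $x,y$, and $E$ has coefficient $p+q-1$ in the relative canonical divisor. Let $E^*\ge E$ be obtained by adding to $E$ the combination of the other exceptional curves which makes it orthogonal to them. Then $E\cdot E^*=(E^*)^2=-1/pq$. The minimal resolution $\G$ of an elementary foliation $\HH$ satisfies
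\begin{equation}\label{E:dic}
K_\G=K_\HH-\sum E_i ,
\end{equation}
with one term for each dicritical point.

\section{The degree of a first integral}\label{S:integral}

Let $\F$ be as in Theorem \ref{T:integral}, and let $n$ be the degree of the generic leaf. A resolution of $\F$ is a fibration over $\PL$ with connected fibers whose supports are nodal. Contract successively the vertical $(-1)$-curves which meet the rest of their fiber in at most two points. We obtain a surface $X$ with a relatively minimal reduced foliation $\G$, whose twigs lie in fibers.

Write $F$ for a generic fiber, $F_b$ for the fiber over $b\in\PL$, and $R_b$ for its reduced support. Put $a=2g-2=P\cdot F>0$. In this section $H$ is the push-forward to $X$ of the class of a line. It is nef, and the blow-up formulas give
\[
H\cdot F=n,\qquad H\cdot K_\G\le d-1,\qquad H\cdot N_\G^*\le-(d+2).
\]
Since $N_\G^*=-2F+\sum_b(F_b-R_b)$, we obtain a form of the classical formula of Darboux:
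\begin{equation}\label{E:darboux}
\sum_b(1-\eta_b)<2,\qquad\text{where }\eta_b=\frac{H\cdot R_b}{n}.
\end{equation}
We will show that for large $n$ this contradicts the hyperbolicity of the base.

Choose a Galois cover $T\to\PL$, of degree $e$, over which the fibration has a stable model $\XX\to T$. Its relative dualizing sheaf $\omega$ is nef. Take a surface with normal crossing fibers over $T$ which dominates $X$ and $\XX$. By the logarithmic ramification formula, the canonical bundle of its foliation exceeds the pull-back of $K_\G$ by an effective divisor contracted in $X$. It also exceeds the pull-back of $\omega$ by an effective divisor contracted in $\XX$. So $P$ and $\omega$ have the same pull-back, and we recover the known identity $\omega^2=eP^2$. In particular the fibration is not isotrivial.

Fix $b\in\PL$ and a point of $T$ over it, with stabilizer $I$. For each component $C_p$ of the stable fiber over this point, let $\kappa_p=\deg\omega|_{C_p}$ and let $I_p\subset I$ be the subgroup acting trivially on $C_p$. The components of $F_b$ on which $P$ is positive are the images of the $C_p$, and the image of $C_p$ has multiplicity $[I:I_p]$. The projection formula gives
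\begin{equation}\label{E:PR}
P\cdot R_b=\sum_p\frac{\kappa_p}{[I:I_p]} .
\end{equation}

The stable fiber is smooth exactly when $F_b$ is a \emph{star}, that is, a smooth central curve with some twigs attached. In that case let $m_b$ be the multiplicity of the central curve. It is the order of an automorphism of the stable fiber, and it is divisible by the order of each twig. If the stable fiber is singular, put $m_b=\infty$. Then
\begin{equation}\label{E:hyp}
\sum_b(1-1/m_b)>2 .
\end{equation}
Otherwise the universal cover of the orbifold $(\PL,(m_b))$ has underlying Riemann surface $\PL$ or $\C$. The period map lifts to this cover and takes values in a bounded domain, so it is constant. By Torelli's theorem the fibration would be isotrivial.

\begin{lemma}\label{L:cusp}
If $m_b=\infty$, then $P\cdot R_b\le12g\,P^2$.
\end{lemma}

\begin{proof}
Let $s$ be a local parameter on $T$. In the dual graph of a stable fiber, give length $k$ to a node with local equation $xy=s^k$. Let $\delta$ be the total length, let $r(p,q)$ be the effective resistance between two vertices, and put $\theta=\sum_{p,q}\kappa_p\kappa_q\,r(p,q)$. We use two inequalities, with sums over the singular fibers of $\XX$:
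\[
(2g+1)\,\omega^2\ge(g-1)\sum\delta,\qquad 2g\,\omega^2\ge\sum\theta .
\]
The first is the slope inequality \cite{CH,Xi}. The second follows from Zhang's inequality $\omega^2\ge\sum\epsilon$ \cite{Zh} and the formula $\epsilon=\frac{\theta}{2g}+\frac{4g-4}{g}\tau$, where $\tau\ge0$ is the tau constant of the graph \cite[Section 4]{Ci}. There are $e/|I|$ fibers over $b$, so each of them satisfies
\begin{equation}\label{E:zhang}
a\delta\le(4g+2)|I|\,P^2,\qquad \theta\le2g|I|\,P^2 .
\end{equation}

Fix $p$. A generator of $I_p$ multiplies a suitable $s$ by a root of unity $\zeta$ of order $|I_p|$. Consider a node $xy=s^k$ joining $C_p$ to $C_q$, where $q=p$ is allowed. The generator fixes this node and acts by $\zeta^k$ on the cotangent line of the second branch. If $o_q$ is the order of its action on $C_q$, it follows that
\begin{equation}\label{E:length}
k\ge|I_p|/o_q .
\end{equation}
If the stable fiber is irreducible, this gives $\delta\ge|I_p|$, and then $P\cdot R_b\le(4g+2)P^2$ by \eqref{E:PR} and \eqref{E:zhang}.

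Suppose it is reducible, and let $C_q\ne C_p$ meet $C_p$ in $j_q\ge1$ nodes. Remove all nodes from $C_q$ and take the quotient by $I_p$. We get a hyperbolic orbifold with at least $j_q$ punctures and with $-\chi=\kappa_q/o_q$. A hyperbolic orbifold with one, two, or $j\ge3$ punctures has $-\chi$ at least $1/6$, $1/2$, or $j-2$ respectively. Hence $j_qo_q\le6\kappa_q$.

By \eqref{E:length}, the edges from $p$ to other vertices therefore have total conductance at most $6(a-\kappa_p)/|I_p|$. Identifying all the other vertices can only decrease resistances, so
\[
r(p,q)\ge\frac{|I_p|}{6(a-\kappa_p)}\qquad\text{for all }q\ne p.
\]
Thus $\theta\ge\frac16\sum_p\kappa_p|I_p|=\frac16|I|\,P\cdot R_b$, and we conclude by \eqref{E:zhang}.
\end{proof}

\begin{lemma}\label{L:square}
Every fiber satisfies $-R_b^2\le8a$.
\end{lemma}

\begin{proof}
We claim that the multiplicities of the $(-1)$-curves in $F_b$ add up to at most $6a$. In a star only the central curve can be a $(-1)$-curve, and $m_b\le4g+2\le6a$ by Wiman's bound on the order of an automorphism.

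If $F_b$ is not a star, a $(-1)$-curve $\Gamma$ meets the rest of $F_b$ in $j\ge3$ points, at most $j-1$ of which lie on twigs. If these twigs have orders $o_i$, then $P\cdot\Gamma=j-2-\sum1/o_i$. This is at least $1/6$, unless $j=3$ and $\Gamma$ meets two twigs $\Gamma',\Gamma''$ which are $(-2)$-curves. In that case $(2\Gamma+\Gamma'+\Gamma'')^2=0$, which is impossible for a divisor supported on a proper part of a fiber. The claim follows from $P\cdot F_b=a$.

On the other components $K_X$ is nonnegative, and $K_X\cdot F_b=a$. Hence $K_X\cdot R_b\le7a$. As $R_b$ is reduced and connected, $-R_b^2\le K_X\cdot R_b+2\le8a$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:integral}]
Put $\rho=n/(d-1)$ and suppose that $\rho\ge144(g+3)\ge720$. We estimate $\eta_b$ in two ways.

Let $N_b$ be the part of $N$ in $F_b$, and put $\nu_b=H\cdot N_b/n$, so that $\sum\nu_b\le1/\rho$. If $m_b<\infty$, the coefficients of $N_b$ on the twigs are at least $1/m_b$. Therefore $R_b\le F_b/m_b+(m_b-1)N_b$, and
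\begin{equation}\label{E:first}
\eta_b\le1/m_b+(m_b-1)\nu_b .
\end{equation}

Next, $\Xi=H/n-P/a$ and $R_b$ lie in the negative semidefinite space $F^\perp$. We have $0\le-a\,\Xi^2\le z$, where $z=2/\rho-P^2/a$. Cauchy--Schwarz and Lemma \ref{L:square} give
\begin{equation}\label{E:second}
\eta_b\le P\cdot R_b/a+\sqrt{8z}.
\end{equation}

We claim that $\eta_b+5/\rho\le1/6$ whenever $m_b\ge7$.
\begin{itemize}
\item If $7\le m_b\le100$, then \eqref{E:first} bounds the left side by $1/m_b+(m_b+4)/720$. This is convex in $m_b$ and less than $0.16$ at both endpoints.
\item If $100<m_b<\infty$, then $P\cdot R_b=a/m_b$, and \eqref{E:second} bounds it by $\frac1{100}+\sqrt{16/720}+\frac5{720}<0.1661$.
\item If $m_b=\infty$, then Lemma \ref{L:cusp} and \eqref{E:second} bound it by
\[
\frac{24g+5}{\rho}-12gz+\sqrt{8z}\le\frac16-\frac{67}{144(g+3)}+\frac1{6g}\le\frac16 .
\]
\end{itemize}

Put $\sigma=\sum_b\big(1-1/\min(m_b,6)\big)$, and let $j$ be the number of points with $m_b\ge7$. Using the claim at these points and \eqref{E:first} at the others, we get
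\[
\sum_b(1-\eta_b)\ge\sigma+5(j-1)/\rho .
\]
Truncating a hyperbolic signature at $6$ cannot produce $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, so \eqref{E:hyp} gives $\sigma\ge2$. If $j=0$ it gives $\sigma\ge2+1/42$. In either case the right side is at least $2$, which contradicts \eqref{E:darboux}.
\end{proof}

\section{The degree of an invariant curve}\label{S:curve}

We rely on the following theorem of Spicer and Svaldi \cite[Theorem 1.4]{SS}. There is $\epsilon_0>0$ such that, for every $0<\epsilon<\epsilon_0$, some integer $m=m(\epsilon)$ has this property: for every foliation $\G$ with canonical (for instance reduced) singularities and $K_\G$ big on a surface $X$, the divisor $K_\G+\epsilon K_X$ is big and $|m(K_\G+\epsilon K_X)|$ is birational.

We can therefore fix absolute positive integers $t,m_0$ such that, for every resolution $(X,\G)$ of a plane foliation of general type, $K_X+(t-1)K_\G$ is big and $|m_0(K_X+tK_\G)|$ is birational. Put
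\[
D=K_X+tK_\G,\qquad A=D^+,\qquad B=D^-,\qquad V=A^2\ge1/m_0^2 .
\]
Note that $K_X\preceq D$ and $K_\G\preceq D$. In this section $c$ denotes an absolute constant, which may change from line to line. By \eqref{E:nef},
\begin{equation}\label{E:small}
Q,Q'\text{ nef and }Q,Q'\preceq cD\quad\Longrightarrow\quad Q\cdot Q'\le c^2V .
\end{equation}
We keep the name $C$ for the strict transform of the invariant curve. Blowing up $X$ does not change $V$, $P\cdot K_X$ or $P\cdot C$, so we assume that $C$ is smooth.

The first step replaces the pencil by Bogomolov's lemma on logarithmic $1$-forms.

\begin{proposition}\label{P:key}
We have $\displaystyle\deg C\le c\,(d-1)\Big(1+\frac{P\cdot(D+C)}{V}\Big)$.
\end{proposition}

\begin{proof}
Let $D+C=U+W$ be the Zariski decomposition. By minimality, $U-A=B+C-W$ is effective. Let $\beta,\nu,w$ be the coefficients of $C$ in $B,N,W$. We have $H\cdot A+H\cdot B\le t(d-1)$ and $H\cdot N\le d-1$. So we may assume that $\beta\le1$ and $t\nu\le1/4$, since otherwise $\deg C\le4t(d-1)$.

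\smallskip\noindent\emph{Case $w\le1/2$.} Let $S$ be the reduced support of $C+N$, which is an invariant simple normal crossing divisor. The line bundle $\Lambda=N_\G^*+S$ is a subsheaf of $\Omega^1_X(\log S)$. By the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} it is not big.

The crossings of $S$ are singular points of $\G$. Hence every component $\Gamma$ of $N$ satisfies
\[
\Lambda\cdot\Gamma=(S-\Gamma)\cdot\Gamma-Z(\G,\Gamma)\le0.
\]
As the support of $N$ is negative definite, every effective divisor in $|m(\Lambda+(t+1)N)|$ contains $m(t+1)N$. So $\Lambda+(t+1)N$ is not big, and neither is the smaller class
\[
U-(t+1)P=N_\G^*+C+(t+1)N-W .
\]
If $U^2>2(t+1)P\cdot U$, this class would have positive square and positive intersection with $U$, and would be big. Therefore
\[
A\cdot U\le U^2\le2(t+1)\,P\cdot U\le2(t+1)\,P\cdot(D+C).
\]
On the other hand $U-A\ge C/2$, so \eqref{E:hodge} gives
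\[
\tfrac12\deg C\le H\cdot U\le2(H\cdot A)(A\cdot U)/V.
\]
These two inequalities settle this case.

\smallskip\noindent\emph{Case $w>1/2$.} Let $C^*=C+\Theta$ be orthogonal to the other components of $W$, where $\Theta\ge0$ is supported on them. Then $C^*$ is nonnegative on every irreducible curve other than $C$. Moreover $U\cdot C^*=0$, and $e=-C\cdot C^*=-(C^*)^2$ is positive.

Contract $(-1)$-curves among the other components of $W$, and among their images, for as long as possible. On the resulting surface $X_1$, every component of the image $\Theta_1$ of $\Theta$ has nonnegative canonical degree. Since $C^*$ is the pull-back of its image $C_1+\Theta_1$,
\[
(K_X+C)\cdot C^*=(K_{X_1}+C_1)\cdot(C_1+\Theta_1)\ge-2 .
\]
It follows that
\[
0=(K_X+C+tP+tN-W)\cdot C^*\ge-2+(w-t\nu)e ,
\]
whence $e\le8$. As $U-A$ is effective, we also have $0=U\cdot C^*\ge A\cdot C^*-(\beta+1-w)e$, whence $0\le A\cdot C^*\le12$. Now \eqref{E:hodge} gives
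\[
\deg C\le H\cdot C^*\le(H\cdot A)\big(24/V+\sqrt{8/V}\big)\le c\,(d-1).\qedhere
\]
\end{proof}

It remains to bound $P\cdot(D+C)$ linearly in $g$ and $V$. For this we need a linear system whose degree is comparable with $V$. We construct it by the method of Ein--Lazarsfeld \cite{EL}, in the version for several points due to Xu \cite{Xu} and K\"uchle \cite{Ku}.

\begin{lemma}\label{L:M}
After blowing up $X$, there is a base point free divisor $M\preceq cD$ with $M^2\ge V/48$.
\end{lemma}

\begin{proof}
Blow up so that the moving part $M_0$ of $|m_0D|$ is free. If $V<48$, take $M=M_0$. Otherwise let $k=\lfloor V/8\rfloor$, and blow up $k$ very general points, with exceptional curves $\E_i$. We claim that $A+2M_0-2\sum\E_i$ is nef.

Let $\Gamma\subset X$ be an irreducible curve with multiplicities $r_i$ at these points, not all zero. If $\sum r_i=1$, it suffices to note that $M_0\cdot\Gamma\ge1$. Suppose $\sum r_i\ge2$, and let $r_1$ be the smallest positive multiplicity. By \cite{EL}, an irreducible curve with multiplicity $r>0$ at a very general point of a surface has self-intersection at least $r(r-1)$. Applying this on the blow-up of the other points gives
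\[
\Gamma^2\ge\sum r_i^2-r_1\ge\frac12\sum r_i^2\ge\frac1{2k}\Big(\sum r_i\Big)^2.
\]
Hence $A\cdot\Gamma\ge\sqrt{V\Gamma^2}\ge2\sum r_i$, which proves the claim. The class is also big, since its square is at least $V-4k$.

On a surface, $H^1(K+\lceil Q\rceil)=0$ for every nef and big $\Q$-divisor $Q$ \cite{Sa}. So the $k$ points impose independent conditions on $K_X+\lceil A\rceil+2M_0$, where $\lceil A\rceil=D-\lfloor B\rfloor$. Thus $K_X+D+3M_0$ has at least $k$ independent sections and defines a birational map. Let $M$ be its moving part, made free by blowing up. Then $M\preceq(2+3m_0)D$. The image spans a projective space of dimension at least $k-1$, so $M^2\ge k-2\ge V/16$.
\end{proof}

\begin{lemma}\label{L:count}
We have $P\cdot K_X\le cV$ and $P\cdot C\le2g+cV$.
\end{lemma}

\begin{proof}
Take $M$ as in Lemma \ref{L:M} and contract successively the $(-1)$-curves orthogonal to it. We get a rational surface $Y$, with a foliation $\HH$, to which $M$ descends. By the cone theorem $L=K_Y+3M$ is nef, and $L\preceq K_X+3M\preceq cD$. So \eqref{E:small} gives
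\begin{equation}\label{E:Y}
|K_Y\cdot M|\le cV,\qquad P\cdot K_Y\le cV,\qquad K_Y^2=(L-3M)^2\ge-cV .
\end{equation}

We next bound $K_\HH\cdot M=K_\G\cdot M\ge0$. For sections $u,u'$ of $M$ and a local generator $\xi$ of $\G$, the expression $u\,\xi(u')-u'\xi(u)$ defines a section of $K_\G+2M$. If $\Gamma$ is invariant and $M\cdot\Gamma>0$, we can choose $u'/u$ nonconstant on $\Gamma$, and then this section does not vanish identically on $\Gamma$. The negative part of $K_\G+2M$ is at most $N$, so it is invariant, and it is contained in the divisor of every nonzero section. It is therefore orthogonal to $M$. Applying \eqref{E:small} to the positive part gives $K_\HH\cdot M\le cV$.

By \eqref{E:mu}, Noether's formula and the Hodge index theorem,
\begin{align*}
\mu(\HH)&=12-\tfrac54K_Y^2+(K_\HH-\tfrac12K_Y)^2\\
&\le12-\tfrac54K_Y^2+\big((K_\HH-\tfrac12K_Y)\cdot M\big)^2/M^2\le cV .
\end{align*}
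By Lemma \ref{L:elem}, some $k\le cV$ blow-ups of $Y$ give an elementary foliation $\HH'$ on a surface $Y'$, with $\mu(\HH')\le cV$. Let $(X',\G')$ be its minimal resolution. We may compute both $P\cdot K_X$ and $P\cdot C$ on $X'$.

Every irreducible curve $\Gamma\subset X'$ satisfies $P\cdot\Gamma\le\max(0,K_{\G'}\cdot\Gamma)$. By \eqref{E:dic}, $P$ is thus zero on the invariant exceptional curves of $X'\to Y'$. A dicritical curve $E_i$ is not a component of $N$, so
\[
P\cdot E_i=P\cdot E_i^*\le K_{\G'}\cdot E_i^*=1/p_iq_i .
\]
Let $\E_1,\dots,\E_k$ be the total transforms of the exceptional curves of $Y'\to Y$. The Hodge index theorem for $M$ and $P+\sum(P\cdot\E_j)\E_j$ gives
\[
\sum(P\cdot\E_j)^2\le(P\cdot M)^2/M^2\le cV.
\]
Since $k\le cV$, it follows that $\sum P\cdot\E_j\le cV$. With \eqref{E:Y} we obtain
\[
P\cdot K_{X'}\le P\cdot K_Y+\sum_jP\cdot\E_j+\sum_i\frac{p_i+q_i-1}{p_iq_i}\le cV ,
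\]
because the last sum has at most $\mu(\HH')$ terms, each at most $1$.

If $C$ is contracted in $Y'$, then $P\cdot C=0$. Otherwise we count the contribution to $Z(\G',C)$ of each singular point of $\HH'$.
\begin{itemize}
\item A reduced point with Milnor number $\mu$ has at most two separatrices, and they contribute at most $1+\mu$.
\item A point $x\partial_x+(ny+x^n)\partial_y$ has one separatrix, which contributes at most $1$.
\item At a dicritical point each of the two axes contributes at most $1$. All other separatrices meet $E_i$ at regular points of $\G'$ and contribute nothing.
\end{itemize}
Hence $Z(\G',C)\le2\mu(\HH')\le cV$, and we conclude by \eqref{E:Z}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:curve}]
By Lemma \ref{L:count} and \eqref{E:small},
\[
P\cdot(D+C)=P\cdot K_X+tP^2+P\cdot C\le2g+cV.
\]
Since $V\ge1/m_0^2$, the theorem follows from Proposition \ref{P:key}.
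\end{proof}

\section{The height}\label{S:height}

The number of blow-ups in a resolution is not bounded in terms of $d$, because dicritical points can have arbitrarily large weight. However, a point of large weight imposes few conditions on pluricanonical sections. We will resolve only the points of small weight, and count conditions at the others.

\begin{lemma}\label{L:RR}
Given $d$ and $b$, there are positive numbers $\varepsilon,\gamma$ and a positive integer $\iota$ with the following property. Let $\F$ be of general type and degree $d$, and let $Y\to\CP$ be a composition of at most $b$ blow-ups such that the induced foliation $\HH$ is elementary. Then, for every positive multiple $m$ of $\iota$,
\[
h^0(Y,mK_\HH-H)\ge\varepsilon m^2-\gamma m .
\]
\end{lemma}

\begin{proof}
Write classes in the basis formed by $H$ and the total transforms $\E_i$ of the exceptional curves. We have $K_\HH=(d-1)H-\sum l_i\E_i$, and $\mu(\HH)\ge0$ gives $\sum(l_i^2+l_i)\le d^2+d+1+b$. So there are finitely many possibilities for the class $K_\HH$.

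On the minimal resolution of $\HH$, formula \eqref{E:dic} reads $K_\HH=P+N+\sum E_i$. Hence $K_\HH$ is big and its negative part is at most $N+\sum E_i$. Each component of this negative part is therefore either exceptional over $\CP$ or the strict transform of an invariant rational curve. By Theorem \ref{T:curve}, such a plane curve has degree, and hence multiplicities, at most $c(d-1)$. So the components have finitely many possible classes.

These classes are linearly independent, and together with $K_\HH$ they determine the Zariski decomposition. Thus its coefficients have a common denominator $\iota$ depending only on $d$ and $b$, and $Q=K_\HH^+$ lies in a finite set of classes of positive square. For $m$ divisible by $\iota$ we have $h^2(mQ-H)=0$, because $(K_Y+H-mQ)\cdot H<0$. The lemma follows from Riemann--Roch for $mQ-H$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:height}]
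Put $\mu=d^2+d+1$. With $\varepsilon(d,b)$ as in Lemma \ref{L:RR}, define
\[
b_0=3\mu,\qquad \varepsilon_j=\varepsilon(d,b_j),\qquad b_{j+1}=b_j+\lceil8\mu/\varepsilon_j\rceil .
\]
These numbers depend only on $d$. By Lemma \ref{L:elem}, after at most $b_0$ blow-ups the foliation is elementary and has $k\le4\mu$ dicritical points. Let $w_1\le\dots\le w_k$ be their weights. Let $j\ge0$ be the first index such that $j=k$ or $w_{j+1}\ge8\mu/\varepsilon_j$. Resolving the first $j$ points gives an elementary foliation $\HH$ on a surface $Y$ obtained from $\CP$ by at most $b_j$ blow-ups.

Let $\G$ be the minimal resolution of $\HH$. By \eqref{E:dic}, the sections of $mK_\G-H$ are those of $mK_\HH-H$ which vanish to order at least $m$ along $E_i$ for all $i>j$. At the $i$-th point this means that the coefficients of the monomials $x^uy^v$ with $p_iu+q_iv<m$ vanish. The number of such monomials is at most
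\[
(m/p_i+1)(m/q_i+1)\le m^2/w_i+3m .
\]
By the choice of $j$ we have $\sum_{i>j}1/w_i\le\varepsilon_j/2$. So, for $m$ divisible by $\iota(d,b_j)$,
\[
h^0(mK_\G-H)\ge\tfrac12\varepsilon_jm^2-\big(\gamma(d,b_j)+12\mu\big)m .
\]
Since $j\le4\mu$, we can choose $m=h(d)$ which is divisible by $\iota(d,b_j)$ and makes the right side positive for every possible $j$. Then $|h(d)K_\G|$ contains $|H|$ plus a fixed divisor, and so it is birational.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}\label{X:one}
Let $g\ge2$ and let $\F$ be the foliation of degree $2$ with first integral
\[
x^{2g+1}y^{2g}(1-x-y).
\]
Its generic level curve is irreducible of degree $4g+2$. The four affine singularities are reduced and nondegenerate. The three singularities at infinity are dicritical, with $(p,q)$ equal to $(1,2)$, $(g,2g+1)$ and $(1,4g+2)$. At these points the generic leaf $F$ has $2g+1$, $2$ and $1$ branches respectively. By \eqref{E:dic},
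\[
K_\G\cdot F=(4g+2)-(2g+4)=2g-2,
\]
so $F$ has genus $g$. Moreover $H-\sum E_i^*\preceq K_\G$, and this class has degree $1$ and square
\[
1-\frac12-\frac1{g(2g+1)}-\frac1{4g+2}\ge\frac3{10}.
\]
It is therefore big, and $\F$ is of general type.
\end{example}

\begin{example}\label{X:two}
Transform the foliation of Example \ref{X:one} by a de Jonqui\`eres map of degree $k$. Place the base point of multiplicity $k-1$ at a reduced singularity, and the $2k-2$ simple base points in general position. The new class of a line is
\[
H'=kH-(k-1)\E_0-\E_1-\dots-\E_{2k-2},
\]
and the blow-ups add $\E_1+\dots+\E_{2k-2}$ to $K_\G$. Intersecting with $H'$, we find that the new foliation has degree $d=3k-1$. It is of general type, and its generic leaf has genus $g$ and degree
\[
k(4g+2)=\tfrac13(4g+2)(d+1).
\]
The invariant lines of Example \ref{X:one} which miss the base points become invariant rational curves of degree $(d+1)/3$.
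\end{example}

We close with what is not settled here. The best possible coefficient of $g(d-1)$ in Theorem \ref{T:integral} lies between $4$ and $144$, and we have not determined it. The constant of Theorem \ref{T:curve} depends on those of \cite{SS}, for which the explicit values in \cite{Va} are very large. Finally, we do not know whether $h(d)$ in Theorem \ref{T:height} can be taken independent of $d$.

\end{document}
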